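\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\fin}{\hfill$\Box$\par\medskip}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}

\begin{document}

\title{The Bethe lattice spin glass: uniqueness of the stable cavity
solution and convergence of population dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The replica symmetry broken cavity equations of the Bethe lattice spin
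glass have several solutions, and the population dynamics used to solve
them comes with no guarantee of finding the right one. We prove, for
symmetric couplings, at any positive temperature and any number of
steps of replica symmetry breaking, that this dynamics is a stochastic
gradient descent for the M\'ezard--Parisi functional. When the
connectivity is three, even, or Poisson distributed, there is exactly
one linearly stable solution for each choice of the Parisi parameters,
and it is the global optimum. The error in the free energy of any other
solution is bounded explicitly by its largest unstable eigenvalue. With
an arbitrarily weak random seeding, large finite populations reach the
optimal solution from every initial condition. On Poisson graphs the
algorithm therefore computes the exact free energy to any accuracy.
\end{abstract}

\section{Introduction}

The mean field theory of spin glasses expresses the free energy through
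a variational principle. In the Sherrington--Kirkpatrick model
\cite{SK} this principle, due to Parisi \cite{Parisi}, is known to be
exact \cite{Guerra,Talagrand}. One also knows how to solve it, because
Auffinger and Chen have shown that the functional is strictly convex
\cite{AC}.

Models with a finite connectivity are harder, since their order
parameter is a hierarchy of distributions of distributions of local
fields. M\'ezard and Parisi \cite{MP} wrote the cavity equations of the
Bethe lattice at one step of replica symmetry breaking (RSB), and solved
them numerically by following a population of sites. This population
dynamics has become a standard tool for diluted spin glasses and random
optimization problems. Formulations with continuous RSB were later
proposed in \cite{ParisiBethe,Concetti}.

Much has since been proved about the variational principle. Every trial
order parameter, with any number $K$ of steps, gives a bound on the free
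energy. This holds for Poisson connectivities \cite{FL,PT} and for
prescribed ones \cite{FLT,LO}. Coja-Oghlan and Perkins obtained exact
variational formulas of a different form on random regular graphs
\cite{CP}. Recently Panchenko \cite{Pan} and OpenAI \cite{OAI} proved
that, for Poisson connectivities, the best hierarchical bound is the
true free energy, and the hierarchical structure of the spin
distributions has been derived in great generality \cite{PanFdS}.

These results do not say how to find the optimum, or how to recognize
it. The functional is not convex, and in the spin glass phase its
stationarity equation has several solutions. In the related problem of
independent sets, direct numerical optimization meets a large number of
local minima \cite{Harangi}. As for population dynamics, the available
theory \cite{OC} controls a fixed number of iterations and relies on a
contraction to reach the fixed point, whereas here the cavity map is not
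a contraction below the critical temperature. Potential functions and
uniqueness theorems are known for the cavity equations of Bayesian
inference \cite{KYMP,YP}, but they use the ordering of channels by
degradation, which is specific to that setting.

Here we solve both problems, for any $K$ and any positive temperature.
There are three results.
\begin{enumerate}
\item For connectivity three, for every even connectivity (including the
value six studied in \cite{MP}) and for Poisson connectivities, the
cavity equation has exactly one linearly stable solution. It is the
global optimum. The distance in free energy from any trial to the
optimum is bounded by quantities computed from that trial alone
(Theorem 1).
\item On every lattice, population dynamics is a stochastic gradient
descent. With $\cN$ sites and lists of $\cM$ fields, its stationary
states solve the cavity equation with a mean square error
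$O(1/\cN+1/\cM)$ (Theorem 2).
\item On the lattices of the first result, a weakly seeded version of
the algorithm reaches the optimum from every initial population
(Theorem 3).
\end{enumerate}
The reason for uniqueness is that a site can be split into two equal
halves joined by an infinitely strong bond. This fixes the sign of the
\emph{fourth} derivative of the functional, which turns out to be a
sufficient substitute for convexity.

Sect.~\ref{s_lat} defines the model, and sect.~\ref{s_eq} recalls the
$K$ step equations. Their stability is analysed in sect.~\ref{s_stab}.
Sect.~\ref{s_algo} treats the algorithm and the limit of many steps.
Sect.~\ref{s_concl} lists what remains open. Three estimates are proved
in the appendices.

\section{The lattices}
\label{s_lat}

The $N$ Ising spins have the energy
$-\sum_{\la ij\ra}J_{ij}\sigma_i\sigma_j$, with independent couplings of
law $P(J)$. We assume throughout that $P(J)$ is even, is not
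concentrated at $0$, and has all its exponential moments finite. This
covers $J=\pm1$ and Gaussian couplings. Keeping the names used in
\cite{MP}, we consider two lattices.
\begin{itemize}
\item B) Fluctuating connectivity \cite{VB}: the number of links is
Poisson with mean $cN/2$, and each link joins two random points. We put
$g(y)=e^{c(y-1)}$.
\item C) The Bethe lattice, i.e.\ the random graph of fixed connectivity
$c=k+1\ge3$. We put $g(y)=y^{k+1}$.
\end{itemize}
In both cases $g$ is the generating function of the connectivity, and
$g'(1)=c$. At inverse temperature $0<\beta<\infty$ we write
$\theta=\tanh\beta J$, $\theta_n=\E\,\theta^n$, and
\be
D=\E\ln\cosh\beta J=\sum_{n=2,4,\ldots}\frac{\theta_n}{n}\ ,\qquad
\Lambda=\frac{g''(1)}{c}\,\theta_2\ .
\ee
On lattice C one has $\Lambda=k\,\E\tanh^2\beta J$, and $\Lambda=1$ is
the critical point \cite{Thouless}.

Some of the results require the condition
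\be
g''''(y)\ge0\quad\text{for all } y\in[-1,1]\ .
\label{star}
\ee
It holds on lattice B, and on lattice C when $k=2$ or $k$ is odd. It is
assumed only where we say so.

\section{The formulation of the $K$ step RSB solution}
\label{s_eq}

This section collects known material \cite{MP,FL,PT} in the form that we
need. We fix $K\ge0$ and Parisi parameters $0<x_1<\dots<x_K<1$. The
case $K=0$ is the replica symmetric theory, and $K=1$ is that of
\cite{MP}.

\subsection{The iterative approach}

In one pure state a site is described by its cavity magnetization
$m=\tanh\beta h$, which lies in $\cX_K=[-1,1]$. Let $\cX_{j-1}$ be the
set of probability measures on $\cX_j$, with the weak topology. All
these spaces are compact. A \emph{site} is an element $Q\in\cX_0$, and
an \emph{order parameter} is a probability law $\pi$ on $\cX_0$. The
\emph{trivial site} has $m=0$ in every state.

Let $l$ branches, with couplings $J_1,\dots,J_l$, merge onto a new spin.
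In one state, the weight $z_K$ and the new magnetization $M_K$ are
defined by
\be
z_K\,(1+\sigma M_K)=\prod_{i=1}^l(1+\sigma\theta^{(i)}m_i)\ ,\qquad
\sigma=\pm1\ ,\qquad \theta^{(i)}=\tanh\beta J_i\ .
\label{merge}
\ee
For $\mathbf Q=(Q_1,\dots,Q_l)\in\cX_{j-1}^l$ one then sets, for
$j=K,\dots,1$,
\begin{align}
z_{j-1}(\mathbf Q)^{x_j}&=\int z_j(\mathbf Q')^{x_j}\prod_iQ_i(dQ_i')\ ,
\label{zrec}\\
M_{j-1}(\mathbf Q)&=\int
\left(\frac{z_j(\mathbf Q')}{z_{j-1}(\mathbf Q)}\right)^{x_j}
\delta_{M_j(\mathbf Q')}\prod_iQ_i(dQ_i')\ \in\cX_{j-1}\ .
\label{Mrec}
\end{align}
The factor $z^x$ is the reweighting $e^{-\beta x\Delta F}$ of the
states. All the $z_j$ lie between $\prod_i(1-|\theta^{(i)}|)$ and
$\prod_i(1+|\theta^{(i)}|)$. The ratio of these two bounds is $e^H$,
where $H=2\beta\sum_i|J_i|$, and in particular $|\ln z_j|\le H$.

When the sites $Q_i\sim\pi_i$ and the couplings are independent, we
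write
\be
V(\pi_1\cdots\pi_l)=\E\ln z_0\ ,\qquad
M(\pi_1\cdots\pi_l)=\text{the law of }M_0\ .
\ee
For $l=0$, $V(1)=0$ and $M(1)$ is concentrated on the trivial site. Both
quantities are symmetric and multilinear in the $\pi_i$. They therefore
extend linearly to formal commuting polynomials $A$ in finite signed
measures. We denote by $\mu(A)$ the \emph{mass} of $A$, obtained by
replacing each measure by its total mass. For a product of $l$ laws, all
the quantities that we shall meet grow at most polynomially with $l$.
We may thus substitute $\pi$ in the entire function $g$ and
differentiate term by term.

The cavity equation now reads
\be
\pi=\cT\pi\ ,\qquad \cT\pi=\frac1c\,M\big(g'(\pi)\big)\ .
\label{cavity}
\ee
On the Bethe lattice $\cT\pi=M(\pi^k)$.

\subsection{A variational formulation}

Apply the recursion (\ref{zrec}) to the weight $b_K=1+\theta mm'$ of a
link between two independent sites of laws $\pi$ and $\pi'$, and put
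$B(\pi,\pi')=\E\ln b_0$. The M\'ezard--Parisi functional is
\be
\Phi(\pi)=\ln2+\frac c2D+V\big(g(\pi)\big)-\frac c2B(\pi,\pi)\ .
\label{Phi}
\ee
On a solution of (\ref{cavity}) it is the cavity value of $-\beta F/N$,
so that maximizing the free energy means minimizing $\Phi$. We call
$\Phi^*$ the infimum over $\pi$ at fixed $x_1,\dots,x_K$, and
$\Phi_\infty$ the infimum of $\Phi^*$ over $K$ and the parameters.

We shall use the following theorem only in Corollaries 1 and 2
(\cite{Pan}, Theorem 2.1; see also \cite{OAI}). On lattice B, with
$J=\pm1$ or standard Gaussian couplings,\footnote{In \cite{Pan} the
formula is stated with $\pi$ concentrated on a single site. The infimum
is the same: a general $\pi$ is such a trial with one more level, in the
limit where the parameter of that level tends to zero.}
\be
\lim_{N\to\infty}\frac1N\E\ln Z=\Phi_\infty\ .
\label{exact}
\ee

\subsection{Connection with the replica formalism}

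Label the states $\alpha$ by the leaves of an infinitely branching tree
of depth $K$. Give them the random weights $w_\alpha$ of the Ruelle
cascade with parameters $x_j$ \cite{Ruelle}. A site $Q$ generates
magnetizations $m_\alpha$, independent of the weights: one places $Q$ at
the root, and draws the label of each child independently from the label
of its parent. The basic property of the cascade (\cite{book},
Theorem 2.9) is that the recursion (\ref{zrec}) computes the average
logarithm of a weighted sum over states. For a link it gives
\be
B(\pi,\pi')=\E\ln\Big(1+\theta\sum_\alpha w_\alpha m_\alpha m'_\alpha\Big)\ .
\label{rpc}
\ee

Draw $n$ states $\alpha_1,\dots,\alpha_n$ independently with the weights
$w$. Their \emph{genealogy} $\tau$ is the table of the depths of the
last common ancestors of all pairs, and we write $|\tau|=n$. For each
$n$ there are finitely many genealogies. Their averaged probabilities
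$p_\tau$ are positive and sum to one. The moment
$f_\tau(Q)=\E\,m_{\alpha_1}\cdots m_{\alpha_n}$ depends on the states
only through $\tau$. If $\tau$ splits at the next level into the
families $\tau_1,\dots,\tau_s$, then
\be
f_\tau(Q)=\prod_{i=1}^s\int f_{\tau_i}(Q')\,Q(dQ')\ ,
\label{frec}
\ee
with $f_\tau(m)=m^{|\tau|}$ at the last level. Thus $f_\tau$ is
continuous and $|f_\tau|\le1$. The averages
$q_\tau(\pi)=\int f_\tau\,d\pi$ are the multi-spin overlaps of the
replica approach \cite{VB,Mottishaw}.

We collect the components with $|\tau|=2,4,\ldots$ into vectors $f(Q)$
and $q(\pi)$, and introduce two scalar products,
\be
\la u,v\ra=\sum_\tau\frac{\theta_{|\tau|}\,p_\tau}{|\tau|}u_\tau v_\tau\ ,
\qquad
(u,v)=\sum_\tau\frac{p_\tau}{|\tau|}u_\tau v_\tau\ ,
\ee
with norms $\|u\|$ and $|u|$ respectively. Let $\Theta$ multiply
$u_\tau$ by $\theta_{|\tau|}$. Then
\be
\la u,v\ra=(u,\Theta v)\ ,\qquad \|u\|\le|u|\ ,\qquad
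|\Theta u|^2\le\theta_2\|u\|^2\ .
\label{norms}
\ee
Expanding the logarithm in (\ref{rpc}), and using the symmetry of
$P(J)$, one finds
\be
B(\pi,\pi')=-\la q(\pi),q(\pi')\ra\ .
\label{Bq}
\ee
This is the identity behind the bounds of \cite{FL,PT}.

The map $\pi\mapsto q(\pi)$ is affine and continuous. Its image $\cQ$ is
therefore convex and compact for the norm $\|\cdot\|$, and it contains
$0$. We call $\cH$ the closed linear span of $\cQ$. One has
$\|q\|^2\le D$ on $\cQ$. Averaging (\ref{rpc}) over the sign of $\theta$
shows that $B\le0$, so that
\be
\|q-q'\|^2\le2D\qquad(q,q'\in\cQ)\ .
\label{diam}
\ee

\section{The stability of the solutions}
\label{s_stab}

\subsection{Splitting a site in two}

Put $S(A)=q(M(A))$, which is linear in $A$. For a single branch $z_K=1$
and $M_K=\theta m$, so that
\be
V(\pi)=0\ ,\qquad S(\pi)=\Theta q(\pi)\ ,\qquad S(1)=0\ .
\label{single}
\ee

\head{Lemma 1:} For any two polynomials,
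\be
V(AA')=V(A)\mu(A')+\mu(A)V(A')-\big(S(A),S(A')\big)\ .
\label{split}
\ee
If $A$ is a product of $l$ laws, then $|S(A)|^2\le8\beta l\,\E|J|$.

\head{Proof:} By linearity we may take $A$ and $A'$ to be products of
laws. Merge the two groups of branches separately, obtaining $(z,M)$ and
$(z',M')$. By (\ref{merge}), the weight for merging all of them is
$z_Kz_K'(1+M_KM_K')$. By induction on (\ref{zrec}) and (\ref{Mrec}), the
weight at level $j$ is $z_jz_j'\,b_j(M_j,M_j')$, where $b_j$ is the link
weight with $\theta=1$. Hence $V(AA')=V(A)+V(A')+\E\ln b_0$.

Reversing all the couplings of the first group leaves $z$ unchanged and
reverses the magnetizations in $M$. We may therefore replace $\theta=1$
by a random sign. Given the couplings, $|M_K|\le\tanh(H/2)<1$, so
(\ref{rpc}) applies. Calling $y$ the sum over states in (\ref{rpc}),
monotone convergence gives
\[
\E\ln b_0=\tfrac12\E\ln(1-y^2)=-\sum_{n=2,4,\ldots}\frac{\E y^n}{n}
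=-\sum_{n=2,4,\ldots}\frac1n\sum_{|\tau|=n}p_\tau S_\tau(A)S_\tau(A')\ .
\]
For $A'=A$ this shows that $|S(A)|^2=2V(A)-V(A^2)$, which is at most
$8\beta l\,\E|J|$ because $|\ln z_0|\le H$. The last series then
converges absolutely for all $A,A'$, and (\ref{split}) follows.\fin

For polynomials of mass zero, (\ref{split}) reduces to
$-V(AA')=(S(A),S(A'))$. This is a reflection positivity, and we can
borrow the method of multiple reflections from Euclidean field theory
\cite{GJ}. Let $\cG$ be the closure of $\{S(A):\mu(A)=0\}$ in the norm
$|\cdot|$. By (\ref{norms}) one has $\cG\subset\cH$. Since
$\Theta q(\pi)=S(\pi-1)$, one also has $\Theta\cH\subset\cG$.

\head{Lemma 2:} For each law $\pi$, the rule $G_\pi S(A)=S(\pi A)$, for
$\mu(A)=0$, defines a self-adjoint operator on $\cG$ with spectrum in
$[-1,1]$. These operators commute.

\head{Proof:} Let $s_j=|S(\pi^jA)|^2$. For $j\ge1$, Lemma 1 gives
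\[
s_j=-V(\pi^{2j}A^2)=\big(S(\pi^{j-1}A),S(\pi^{j+1}A)\big)
\le\sqrt{s_{j-1}s_{j+1}}\ .
\]
If $s_1>s_0$, this forces $s_0>0$ and $s_j\ge s_0(s_1/s_0)^j$, whereas
Lemma 1 gives $s_j=O(j)$. Hence $s_1\le s_0$, so that $G_\pi$ is well
defined and is a contraction. It is symmetric because
$(S(\pi A),S(A'))=-V(\pi AA')$. Commutativity is inherited from the
polynomials.\fin

The operator $G_\pi$ describes the grafting of one more branch. We
extend it linearly to signed measures.

\subsection{The stability operator}

Define on $\cH$ the operator
\be
L=\frac1c\,g''(G_\pi)\,\Theta\ .
\ee
Consider a segment $\pi_t=\pi_0+t\delta$, where $\delta=\pi_1-\pi_0$ is
the difference of two laws and $0\le t\le1$. We write $q_t=q(\pi_t)$,
$v=q_1-q_0$ and $\varphi(t)=\Phi(\pi_t)$.

\head{Lemma 3:} The quantities $\Phi(\pi)$, $q(\cT\pi)$ and $L$ depend
only on $q=q(\pi)$. Call them $\Phi(q)$, $\cT q$ and $L(q)$, and let
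$r(q)=\cT q-q$. The operator $L(q)$ is self-adjoint and compact. Its
norm is at most $\Lambda$, and it is continuous in $q$ for the operator
norm. Along a segment,
\begin{gather}
\frac{d}{dt}\cT q_t=L(q_t)v\ ,\qquad
\varphi'(t)=-c\,\la r(q_t),v\ra\ ,\qquad
\varphi''(t)=c\,\la v,(1-L(q_t))v\ra\ ,
\label{der12}\\
\varphi''''(t)=-\big(S(\delta^2),\,g''''(G_{\pi_t})\,S(\delta^2)\big)\ .
\label{der4}
\end{gather}

\head{Proof:} We have $q(\cT\pi_t)=S(g'(\pi_t))/c$ and
$S(\delta)=\Theta v$. The derivative of $q(\cT\pi_t)$ is therefore
$S(g''(\pi_t)\delta)/c=Lv$. By (\ref{Bq}), (\ref{single}) and
(\ref{split}),
\[
\varphi'=V(g'(\pi_t)\delta)+c\la q_t,v\ra
=-\big(S(g'(\pi_t)),\Theta v\big)+c\la q_t,v\ra
=-c\la q(\cT\pi_t)-q_t,v\ra\ .
\]
This gives (\ref{der12}). The case $v=0$ shows that $\Phi$ and
$q(\cT\pi)$ depend only on $q$. The link term is quadratic in $t$, so
$\varphi''''=V(g''''(\pi_t)\delta^4)$. Splitting this polynomial into
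$\delta^2$ and $g''''(\pi_t)\delta^2$ gives (\ref{der4}).

Next, $\la u,Lv\ra=(\Theta u,g''(G_\pi)\Theta v)/c$. This form is
symmetric, and it is bounded by $\Lambda\|u\|\|v\|$ by (\ref{norms}) and
Lemma 2. The map $\Theta:\cH\to\cG$ is compact, because $\theta_n\to0$
and there are finitely many genealogies of each size. Thus $L$ is
compact.

Finally, let $A$ have mass zero, and let $A(G)$ be the bounded operator
obtained by replacing each measure in $A$ by its grafting operator. Then
\[
(G_\pi-G_{\pi'})S(A)=S\big(A(\pi-\pi')\big)
=A(G)\,\Theta\big(q(\pi)-q(\pi')\big)\ .
\]
The contractions $G_\pi$ thus depend only on $q$, and are strongly
continuous in $q$. The same holds for $g''(G_\pi)$. Composition with the
compact map $\Theta$ turns strong continuity into norm continuity.\fin

Two consequences will be used often. The residual $r$ is Lipschitz with
constant $1+\Lambda$, and for $q,q+v\in\cQ$,
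\be
\big|\Phi(q+v)-\Phi(q)+c\la r(q),v\ra\big|\le\frac c2(1+\Lambda)\|v\|^2\ .
\label{taylor}
\ee

We call $q\in\cQ$ a \emph{solution} if $r(q)=0$. Nothing is lost by
working with $q$ instead of $\pi$. Every law $\cT\pi$ is invariant under
the reversal of all the magnetizations of a site, so its odd moments
vanish. The vector $q$ then determines all the moments of the array
$(m_\alpha)$, hence its law, and the site is recovered from this array
by the law of large numbers, one level at a time. Thus solutions in
$\cQ$ and solutions of (\ref{cavity}) are in one to one correspondence.

Let $\lambda(q)$ be the top of the spectrum of $L(q)$. A solution is
\emph{stable} if $\lambda(q)\le1$, marginal stability being included.
Otherwise it is \emph{unstable}. We shall see in sect.~\ref{s_algo} that
$L-1$ is the linearization of population dynamics.

\head{Lemma 4:} Every local minimum of $\Phi$ on $\cQ$ is a stable
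solution.

\head{Proof:} At a local minimum $q$, the derivative of $\Phi$ towards
$\cT q\in\cQ$ is $-c\|r(q)\|^2$. Hence $r(q)=0$.

Let $\Gamma$ be the closed convex cone generated by $\cQ-q$, and
$L=L(q)$. Minimality gives $\la v,(1-L)v\ra\ge0$ on $\Gamma$. We extend
this to $\cH$ by an argument of Perron--Frobenius type. Since $\cT$ maps
$\cQ$ into itself and fixes $q$, its derivative $L$ maps $\Gamma$ into
itself, and so does $e^{tL}$ for $t\ge0$. Suppose that
$\lambda=\lambda(q)>1$. It is then an isolated eigenvalue. As $\Gamma$
spans a dense subspace, some $v\in\Gamma$ has a nonzero projection $u$
on its eigenspace. But $u=\lim_{t\to\infty}e^{t(L-\lambda)}v$ belongs to
$\Gamma$, and $\la u,(1-L)u\ra<0$, a contradiction.\fin

In particular $\Phi^*$ is attained at a stable solution. By (\ref{diam})
and (\ref{taylor}),
\be
0\le\Phi-\Phi^*\le\Delta\equiv c(1+\Lambda)D\qquad\text{on }\cQ\ .
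\label{range}
\ee

\subsection{Uniqueness of the stable solution}

\head{Theorem 1:} Assume (\ref{star}). For every $\beta$, $K$ and
$x_1,\dots,x_K$, the cavity equation has exactly one stable solution
$q^*$. It is the global minimum of $\Phi$, and there is no other local
minimum. Moreover, for every $q\in\cQ$,
\be
0\le\Phi(q)-\Phi^*\le c\sqrt D\,\|r(q)\|
+\frac{cD}{3}\,\big(\lambda(q)-1\big)_+\ .
\label{certificate}
\ee

\head{Proof:} By Lemma 2 and (\ref{star}), the operator $g''''(G_\pi)$
is nonnegative. So (\ref{der4}) gives $\varphi''''\le0$ on every
segment. Integration by parts gives the identity
\be
\varphi(1)-\varphi(0)=\frac13\varphi'(0)+\frac23\varphi'(1)
-\frac16\varphi''(1)+\frac16\int_0^1t^2(1-t)\,\varphi''''(t)\,dt\ .
\label{hermite}
\ee
Take for $q_0$ a global minimum, so that $\varphi'(0)=0$, and take
$q_1=q$. Then
\[
\Phi(q)-\Phi^*\le\frac{2c}3\|r(q)\|\,\|v\|
+\frac c6\big(\lambda(q)-1\big)\|v\|^2\ .
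\]
With (\ref{diam}) this proves (\ref{certificate}). Every stable solution
is therefore a global minimum. By Lemma 4, so is every local minimum.

It remains to show that two global minima $q_0,q_1$ coincide. On the
segment between them, $\varphi''$ is concave and nonnegative at both
ends. Thus $\varphi$ is convex, and hence constant. Every $q_t$ is then
a minimum, so that $S(g'(\pi_t))=cq_t$ for all $t$. Put
$A=g''(\pi_0)/c$. Differentiating once and twice at $t=0$ gives
\[
v=S(A\delta)\in\cG\ ,\qquad S\big(g'''(\pi_0)\delta^2\big)=0\ .
\]
On lattice C, $g''(y)=yg'''(y)/(k-1)$, and on lattice B, $g''=g'''/c$.
In both cases the second relation implies $S(A\delta^2)=0$. For any law
$\rho$, Lemma 1 then yields
\[
|(G_\rho-1)v|^2=-V\big(A^2(\rho-1)^2\delta^2\big)
=\big(S(A(\rho-1)^2),\,S(A\delta^2)\big)=0\ .
\]
So $v$ is fixed by every grafting operator. For each $n\ge1$ it follows
that
\[
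S\big(A(\pi_1^n-\pi_0^n)\big)
=\sum_{a+b=n-1}G_{\pi_1}^aG_{\pi_0}^b\,v=n\,v\ .
\]
Since $A(G)$ is a contraction, the left side has norm at most
$|S(\pi_1^n)|+|S(\pi_0^n)|$, which is $O(\sqrt n)$ by Lemma 1. Hence
$v=0$.\fin

As a check, take the paramagnetic solution $q=0$. There $G_\pi=1$ and
$L=g''(1)\Theta/c$, so that $\lambda=\Lambda$ for every $K$. This
solution is thus optimal exactly when $\Lambda\le1$, in agreement with
the known critical point. For the example $k=5$, $K=1$ of \cite{MP}, the
theorem shows that at each temperature and each $x$, a stable solution
cannot be improved by any other one step trial with the same $x$.

\section{Solving the $K$ step RSB equations}
\label{s_algo}

\subsection{Population dynamics as a gradient descent}

A site is stored as a tree of depth $K$, with $\cM$ children per node
and a magnetization on each leaf. We identify it with an element of
$\cX_0$ by taking the empirical distribution of the children of each
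node. For $K=1$ it is a list of $\cM$ fields. The population consists of
$\cN$ such sites. One step of the algorithm is as follows.
\begin{enumerate}
\item Draw $l$ with generating function $g'/c$ (on the Bethe lattice
$l=k$). Draw $l$ couplings, and $l$ sites from the population with
replacement.
\item Merge these sites recursively, producing a weight $\hat z_0$ and a
new site $\hat M_0$. At the leaves use (\ref{merge}). To merge $l$ nodes
of depth $j-1$:
\begin{enumerate}
\item Choose a random child of each node and merge these $l$ children.
Do this $\cM$ times independently, obtaining $(\hat z_j^a,\hat M_j^a)$
for $a=1,\dots,\cM$.
\item Set $(\hat z_{j-1})^{x_j}=\cM^{-1}\sum_a(\hat z_j^a)^{x_j}$.
\item Give the new node $\hat M_{j-1}$ its $\cM$ children by independent
draws among the $\hat M_j^a$, with probabilities proportional to
$(\hat z_j^a)^{x_j}$.
\end{enumerate}
\item Replace a uniformly chosen member of the population by $\hat M_0$.
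\end{enumerate}
A \emph{sweep} consists of $\cN$ steps. For $K=1$ this is algorithm B of
\cite{MP}, except that the pairing of fields, the resampling and the
choice of the replaced site are all made by independent random draws.

Let $q^{(n)}\in\cQ$ be the average of $f(Q)$ over the population after
$n$ steps. Then
\be
q^{(n+1)}=q^{(n)}+\frac{\xi_n}{\cN}\ ,\qquad\|\xi_n\|^2\le2D\ ,\qquad
\E[\xi_n\mid\text{past}]=r(q^{(n)})+\zeta_n\ .
\label{step}
\ee
Here $\xi_n$ is the difference between the values of $f$ on the new site
and on the removed one. The bias $\zeta_n$ is due to the finite lists.
Appendix I shows that $\|\zeta_n\|^2\le C_1/\cM$, with a constant $C_1$
which does not depend on the population.

When time is measured in sweeps, (\ref{step}) is a discretization of
\be
\frac{dq}{dt}=r(q)\ .
\label{flow}
\ee
This equation has a Lipschitz right side. Its solutions exist for all
$t\ge0$ and stay in $\cQ$, as one sees by iterating the integral form
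$q(t)=e^{-t}q(0)+\int_0^te^{s-t}\,\cT q(s)\,ds$.

Over $t$ sweeps, the martingale part of (\ref{step}) has mean square at
most $2Dt/\cN$. The bias contributes at most $t\sqrt{C_1/\cM}$, and the
discretization $O(t/\cN)$. Gronwall's inequality therefore gives
\be
\E\|q^{(t\cN)}-q(t)\|\le e^{(1+\Lambda)t}
\Big[\E\|q^{(0)}-q(0)\|+C(1+t)\big(\cN^{-1/2}+\cM^{-1/2}\big)\Big]\ .
\label{track}
\ee
In practice one lets $t$ grow at fixed $\cN$ and $\cM$, and then
(\ref{track}) says nothing. The next theorem covers this order of
limits, and does not need (\ref{star}).

\head{Theorem 2:} On lattices B and C, for every connectivity, $\beta$,
$K$ and $x_1,\dots,x_K$, the flow (\ref{flow}) is the gradient flow of
$\Phi/c$ for the scalar product $\la\cdot,\cdot\ra$, and
\be
\frac{d\Phi}{dt}=-c\,\|r(q)\|^2\ .
\label{Htheorem}
\ee
All its limit points are solutions. For finite populations, any initial
condition and any number $t\ge1$ of sweeps,
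\be
\frac1{t\cN}\sum_{n=0}^{t\cN-1}\E\|r(q^{(n)})\|^2
\le2(1+\Lambda)D\Big(\frac1t+\frac1\cN\Big)+\frac{C_1}{\cM}\ .
\label{residual}
\ee
In a stationary state, $\E\|r\|^2\le2(1+\Lambda)D/\cN+C_1/\cM$.

\head{Proof:} The gradient property and (\ref{Htheorem}) follow from
(\ref{taylor}). Since $\Phi$ is bounded, $\|r(q(t))\|^2$ is integrable.
It is also Lipschitz in $t$, so it tends to zero.

For finite populations, insert (\ref{step}) into (\ref{taylor}) and use
$2\la r,r+\zeta\ra\ge\|r\|^2-\|\zeta\|^2$. This gives
\[
\E\Phi(q^{(n+1)})-\E\Phi(q^{(n)})\le
-\frac{c}{2\cN}\Big(\E\|r(q^{(n)})\|^2-\frac{C_1}\cM\Big)
+\frac{\Delta}{\cN^2}\ .
\]
Sum over $n<t\cN$. By (\ref{range}) the left side sums to at least
$-\Delta$, which proves (\ref{residual}). In a stationary state all the
terms of the average are equal, and one lets $t\to\infty$.\fin

\subsection{Convergence to the stable solution}

The algorithm cannot reach $q^*$ from every initial condition without
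some help: a population of trivial sites stays trivial for ever. A very
weak perturbation is enough to remove this obstacle.

Fix a probability $\nu$ on $\cX_0$ which gives positive weight to every
nonempty open set. For $K=1$ one may take the law of the empirical
distribution of a geometric number of independent uniform points of
$[-1,1]$. A \emph{seeding of strength $\eta$} consists in drawing one
site $Y$ from $\nu$, sampling from it a tree with $\cM$ children per
node, and overwriting each member of the population by this tree,
independently with probability $\eta$. For infinite populations its
effect is
\be
q\ \longrightarrow\ (1-\eta)\,q+\eta f(Y)\ .
\label{seed}
\ee
The seeded algorithm repeats a \emph{period} made of one seeding
followed by a fixed number of ordinary sweeps. It never evaluates $\Phi$
and never rejects a move.

\head{Theorem 3:} Assume (\ref{star}), and fix $\beta$, $K$, the $x_j$
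and $\nu$. For every $\epsilon>0$ there are constants $a,a',\eta_0>0$
with the following property. Let $0<\eta\le\eta_0$, let a period contain
$\lceil a\ln(1/\eta)\rceil$ sweeps, and let $\cN,\cM\ge\eta^{-a'}$. Then
for every initial population and every $n\ge a\ln(1/\eta)$, the vector
$q$ obtained after $n$ periods satisfies
\be
\E\,\Phi(q)-\Phi^*\le\epsilon\ ,\qquad\E\,\|q-q^*\|\le\epsilon\ .
\ee

\head{Proof:} Let $U_n\in[0,\Delta]$ be the value of $\Phi-\Phi^*$ after
$n$ periods, and let $\epsilon'>0$. Consider first an ideal period, made
of (\ref{seed}) followed by the flow. By (\ref{diam}) and (\ref{der12}),
$\Phi$ is Lipschitz with constant $c\sqrt{2D}$, so the seeding raises it
by at most $2cD\eta$. The flow never raises it.

By Theorem 1, all the solutions with $\Phi\ge\Phi^*+\epsilon'$ are
unstable. Appendix II deduces the following. If $U_n\ge\epsilon'$, $a$
is large and $\eta$ is small, the flow lowers $\Phi$ on average by at
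least $h=\gamma/\ln(1/\eta)$, where $\gamma>0$ does not depend on $a$ or
$\eta$. We may assume $h\le\Delta$.

For finite populations the seeding differs from (\ref{seed}) by
$O(\cN^{-1/2}+\cM^{-1/2})$ in mean. This follows from the independence
of the replacements and from the remark in Appendix I. By (\ref{track}),
if $a'$ is large enough in terms of $a$ and $\eta_0$ is small enough,
the mean values of $\Phi$ after a real and an ideal period differ by at
most $\eta$. With $C_2=2cD+1$ we get
\[
\E[U_{n+1}\mid\text{past}]\le U_n+C_2\eta-h\,\mathbf 1_{U_n\ge\epsilon'}
\le U_n+C_2\eta-\frac h\Delta(U_n-\epsilon')\ .
\]
Iterating this inequality gives
\[
\E U_n\le\epsilon'+\frac{C_2\Delta}{\gamma}\,\eta\ln\frac1\eta
+\Delta\exp\Big(-\frac{\gamma n}{\Delta\ln(1/\eta)}\Big)\ .
\]
For $a$ large, $\eta_0$ small and $n\ge a\ln(1/\eta)$, the right side is
at most $3\epsilon'$.

Finally, $q^*$ is the only minimum of the continuous function $\Phi$ on
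the compact set $\cQ$. There is thus a constant $C_\epsilon$ such that
$\|q-q^*\|\le\epsilon/2+C_\epsilon(\Phi(q)-\Phi^*)$ on $\cQ$. Both
claims follow by taking $\epsilon'$ small.\fin

\subsection{The limit of many steps}

The Parisi parameters need not be optimized. Appendix III shows that the
choice $x_j=j/(K+1)$ gives
\be
0\le\Phi^*-\Phi_\infty\le\frac{C_3}{K+1}\ ,\qquad
C_3=c\beta^2\,\E\big[J^2e^{2\beta|J|}\big]\ .
\label{grid}
\ee
Combining this with Theorem 3 and (\ref{exact}) we obtain:

\head{Corollary 1:} Under the conditions of Theorem 3, with
$x_j=j/(K+1)$, the seeded algorithm produces a population such that
\[
\E\,|\Phi(q)-\Phi_\infty|\le\epsilon+\frac{C_3}{K+1}\ .
\]
On lattice B, with $J=\pm1$ or Gaussian couplings, it thus computes the
exact free energy to any accuracy, at every connectivity and every
positive temperature.
\medskip

A $K$ step solution $\pi$ is also a solution for any larger finite set
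of parameters, with the same value of $\Phi$. One simply inserts levels
at which all the distributions are Dirac masses. Let
$\lambda_\infty(\pi)\le\Lambda$ be the supremum of its top eigenvalue
over all these refinements. The condition $\lambda_\infty\le1$ expresses
stability against any further breaking of replica symmetry, in the
spirit of de Almeida and Thouless \cite{AT}.

\head{Corollary 2:} Assume (\ref{star}). Every solution $\pi$, with any
number of steps, satisfies
\be
\Phi(\pi)-\frac{cD}3\big(\lambda_\infty(\pi)-1\big)_+
\le\Phi_\infty\le\Phi(\pi)\ .
\label{twosided}
\ee
One has $\Phi(\pi)=\Phi_\infty$ if and only if
$\lambda_\infty(\pi)\le1$. Whenever (\ref{exact}) applies,
(\ref{twosided}) bounds the true free energy from both sides.

\head{Proof:} The solution $\pi$ and any other trial can be regarded as
trials for the union of their sets of parameters. Apply
(\ref{certificate}) for this union, and take the infimum over the other
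trial. This proves (\ref{twosided}). Conversely, if
$\Phi(\pi)=\Phi_\infty$, then $\pi$ is a minimum for every refinement,
and Lemma 4 gives $\lambda_\infty(\pi)\le1$.\fin

\section{Conclusion}
\label{s_concl}

The procedure of \cite{MP} is to iterate the cavity equation on a
population and to accept the fixed point which is reached. We have shown
that this iteration is a descent method at every level of RSB. Under
(\ref{star}) the functional has no false minimum: a linear stability
test certifies global optimality, and a weak seeding guarantees that the
optimum is found.

Several questions remain. For odd connectivities $k+1\ge5$ we have
proved Theorem 2 but not Theorems 1 and 3, because the operator
$G_\pi^{k-3}$ in (\ref{der4}) need not be positive. The constants in
Theorems 1 and 2 are explicit. Those of Theorem 3 come from a
compactness argument, and the memory required is $\cN\cM^K$, so we do
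not claim a running time polynomial in $1/\epsilon$. On lattice C the
algorithm computes $\Phi_\infty$, the best bound of the hierarchical
scheme, and we have not addressed its equality with the true free
energy. Finally, external fields and interactions among more than two
spins lie outside the present analysis. In the latter case the link term
is no longer quadratic, and the fourth derivative need not have a sign.

\section*{Appendix I: The effect of finite lists}

We compare the random merging of sect.~\ref{s_algo} with the exact one.
For $K=0$ they coincide and $C_1=0$, so let $K\ge1$. The couplings and
the incoming sites are fixed, and $\|\cdot\|_2$ denotes the root mean
square over the random draws.

\head{Lemma 5:} For every genealogy $\tau$,
\be
\|f_\tau(\hat M_0)-f_\tau(M_0)\|_2\le
|\tau|\,\Big(\frac{6e^H}{x_1}\Big)^K\frac1{\sqrt\cM}\ .
\label{bias}
\ee

\head{Proof:} Put $s=\cM^{-1/2}$. Suppose that at depth $j$, for all
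inputs and all genealogies, of even or odd size,
\[
\|\ln\hat z_j-\ln z_j\|_2\le e_j\ ,\qquad
\|f_\tau(\hat M_j)-f_\tau(M_j)\|_2\le|\tau|\,e_j\ .
\]
This holds at depth $K$ with $e_K=0$. Let
$z_+=\prod_i(1+|\theta^{(i)}|)$. The normalized weights
$W=(z_j/z_+)^{x_j}$ and $\hat W=(\hat z_j/z_+)^{x_j}$ lie in
$[e^{-H},1]$, and $|\hat W-W|\le|\ln\hat z_j-\ln z_j|$.

Let $I$ and $I_\tau$ be the exact averages of $W$ and $Wf_\tau(M_j)$
over the choice of the children. Let $\hat I$ and $\hat I_\tau$ be the
averages of $\hat W$ and $\hat Wf_\tau(\hat M_j)$ over the $\cM$ draws.
An average of $\cM$ independent variables bounded by one has standard
deviation at most $s$. Hence
\[
\|\hat I-I\|_2\le e_j+s\ ,\qquad
\|\hat I_\tau-I_\tau\|_2\le(1+|\tau|)e_j+s\ .
\]
Since $|\hat I_\tau|\le\hat I$ and $I\ge e^{-H}$, we have
$|\hat I_\tau/\hat I-I_\tau/I|\le e^H(|\hat I_\tau-I_\tau|+|\hat I-I|)$.
The final resampling adds an error at most $s$. The integrals of
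$f_\tau$ against $\hat M_{j-1}$ and $M_{j-1}$ therefore differ by at
most $3e^H|\tau|(e_j+s)$.

In the product (\ref{frec}) all the factors are bounded by one, so the
errors add. Also $\|\ln\hat z_{j-1}-\ln z_{j-1}\|_2\le e^H(e_j+s)/x_j$.
We can thus take $e_{j-1}=(3e^H/x_1)(e_j+s)$, which gives
$e_0\le(6e^H/x_1)^Ks$.\fin

We now average (\ref{bias}) over $l$, the couplings and the incoming
sites, and sum the squares with the weights of $\|\cdot\|$. This gives
$\|\zeta_n\|^2\le C_1/\cM$, with
\be
C_1=\Big(\frac6{x_1}\Big)^{2K}\big(\E e^{KH}\big)^2
\sum_{n=2,4,\ldots}n\,\theta_n\ .
\ee
The last sum equals $\frac12\E\sinh^2(2\beta J)$. All the factors are
finite by our assumption on $P(J)$.

\head{Remark:} The same induction, with all weights equal to one,
applies to a tree $\hat Y$ sampled from a given site $Y$. It gives
$\E\|f(\hat Y)-f(Y)\|^2=O(1/\cM)$, uniformly in $Y$.

\section*{Appendix II: Escape from the unstable solutions}

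The solutions need not be isolated, so we do not use stable manifolds.
We compare instead the trajectories produced by two independent seeds.
This idea comes from the analysis of perturbed gradient descent
\cite{Jin}.

\head{Lemma 6:} Let $\epsilon>0$, and suppose that every solution in
$\cQ_\epsilon=\{q\in\cQ:\Phi(q)\ge\Phi^*+\epsilon\}$ is unstable. There
are $a_0,\gamma,\eta_0>0$ such that, for $\eta\le\eta_0$ and
$q\in\cQ_\epsilon$, the flow started at $q(0)=(1-\eta)q+\eta f(Y)$
satisfies
\be
\E\big[\Phi(q(0))-\Phi(q(t))\big]\ge\frac{\gamma}{\ln(1/\eta)}
\qquad\text{for all }t\ge a_0\ln(1/\eta)\ .
\ee

\head{Proof:} Fix a solution $\bar q\in\cQ_\epsilon$. The compact
operator $\bar L=L(\bar q)$ has finitely many eigenvalues above one, and
at least one. Let $1+\omega$ be the smallest of them, and let $\Pi$
project orthogonally on the sum of their eigenspaces.

The random vector $\Pi f(Y)$ is not almost surely constant. Otherwise
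$\Pi f$ would be constant on $\cX_0$, since $f$ is continuous and $\nu$
has full support. It vanishes on the trivial site, so we would have
$\Pi\cQ=\{0\}$, which is impossible because $\cQ$ spans $\cH$. Hence
there are $\kappa\in(0,1]$ and $p>0$ such that two independent seeds
satisfy
\be
\|\Pi(f(Y)-f(Y'))\|^2\ge2D\kappa^2
\label{good}
\ee
with probability at least $p$. By Lemma 3 we can choose $\varrho>0$ so
that $\|L(q)-\bar L\|\le\omega\kappa^2/4$ whenever
$\|q-\bar q\|\le3\varrho$.

Let $\|q-\bar q\|<\varrho$ and $\eta\sqrt{2D}\le\varrho$. The two seeded
trajectories then start within $2\varrho$ of $\bar q$. Call $v(t)$ their
difference. As long as both remain within $3\varrho$ of $\bar q$,
(\ref{der12}) gives $dv/dt=(\bar L-1)v+R(t)v$, with
$\|R(t)\|\le\omega\kappa^2/4$. Put
\[
y=\|\Pi v\|^2-\frac{\kappa^2}2\|v\|^2\ .
\]
The operator $\bar L-1$ is at least $\omega$ on the range of $\Pi$, and
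at most $0$ on its orthogonal complement. The operator $\Pi-\kappa^2/2$
has norm at most one. Therefore
\[
\frac{dy}{dt}\ge2\Big(1-\frac{\kappa^2}2\Big)\omega\|\Pi v\|^2
-\frac{\omega\kappa^2}2\|v\|^2\ge\omega y\ .
\]
On the event (\ref{good}) one has $y(0)\ge D\kappa^2\eta^2$, while
$y\le2D$ at all times by (\ref{diam}). So at least one trajectory leaves
the ball of radius $3\varrho$ before the time
$t_\eta=\omega^{-1}\ln(3/\kappa^2\eta^2)$.

A single seeded trajectory thus leaves by this time with probability at
least $p/2$. In doing so it travels a distance at least $\varrho$. By
(\ref{Htheorem}) and the Schwarz inequality, $\Phi$ then decreases by
\[
c\int_0^{t_\eta}\Big\|\frac{dq}{dt}\Big\|^2dt\ge\frac{c\varrho^2}{t_\eta}\ .
\]
This proves the claim for all $q$ in the open ball of radius $\varrho$
around $\bar q$.

The solutions in $\cQ_\epsilon$ form a compact set, so finitely many
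such balls cover them. The rest of $\cQ_\epsilon$ is compact, and on it
$\|r\|\ge r_0>0$. Within a distance $r_0/(2+2\Lambda)$ of such a point,
$\|r\|\ge r_0/2$. For small $\eta$ the seeded trajectory stays in this
neighbourhood for a time bounded away from zero, since its speed is at
most $\sqrt{2D}$. So $\Phi$ decreases by a fixed positive amount. Taking
the worst of finitely many constants completes the proof.\fin

\section*{Appendix III: Equally spaced Parisi parameters}

We need a bound on the dependence of (\ref{zrec}) on the parameters
which is uniform in the number of levels. For a function $X=X_K$ of the
last level, define $X_{j-1}=x_j^{-1}\ln\E_je^{x_jX_j}$, where $\E_j$
averages over level $j$. When $x_j=0$ this means $X_{j-1}=\E_jX_j$. Call
the result $[X]_x=X_0$. It is nondecreasing in $X$ and in each $x_j$,
and adding a constant to $X$ adds the same constant to it.

\head{Lemma 7:} If $0\le X\le H$, $0<s\le1$ and
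$0\le x_j\le x_j'\le x_j+s$ for all $j$, then
\be
0\le[X]_{x'}-[X]_x\le\tfrac12\,sH^2e^H\ .
\ee

\head{Proof:} By monotonicity we may take $x_j'=x_j+s$. Let
$\psi(X)=(e^{sX}-1)/s$. Put $u=e^{x_j\psi}$, or $u=\psi$ if $x_j=0$. For
$X\ge0$ one has $u''/u'=x_j\psi'+s\ge x_j'$. This says that $u$ is a
convex function of $e^{x_j'X}$. Jensen's inequality gives, for any
$X_j\ge0$,
\[
\psi\Big(\frac1{x_j'}\ln\E_je^{x_j'X_j}\Big)
\le\frac1{x_j}\ln\E_je^{x_j\psi(X_j)}\ .
\]
Iterating over the levels, $\psi([X]_{x'})\le[\psi(X)]_x$. It remains to
use $X\le\psi(X)\le X+sH^2e^H/2$ on $[0,H]$.\fin

To prove (\ref{grid}), take any trial, with any number of steps, and
round its parameters down to multiples of $s=1/(K+1)$. The site term $V$
does not increase. By Lemma 7 with $H=2\beta|J|$, the link term $-cB/2$
increases by at most $sC_3$.

The rounded expression is the value of $\Phi$ on a trial with
$x_j=j/(K+1)$. Indeed, by Fubini's theorem, two consecutive levels with
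the same parameter can be fused by replacing a distribution of
distributions by its mean. Levels with parameter zero are fused with
$\pi$ in the same way. Missing values of the parameter are supplied by
levels of Dirac masses. Taking the infimum over the original trial gives
(\ref{grid}).

\end{document}
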